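\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\Cc}{\mathbf{C}}
\newcommand{\Rr}{\mathbf{R}}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Qq}{\mathbf{Q}}
\newcommand{\Aa}{\mathbf{A}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\proba}{\mathbf{P}}
\newcommand{\expect}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
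\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{The number of rigid representations of a random group of deficiency one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be a complex semisimple group, and let $\Gamma$ be a group with $k\geq 2$ generators and $k-1$ random relators of length $n$. We prove that, with probability tending to one, the number of conjugacy classes of locally rigid Zariski-dense representations of $\Gamma$ in $\G$ has order of magnitude $n^{(k-1)\dim\G}$, which is the largest that B\'ezout's theorem allows. The result is unconditional, and for any fixed prime $p$, a positive proportion of these representations are defined over $\Qq_p$. The proof combines large deviation estimates for products of random $p$-adic matrices with the explicit solution of an equation in $\G$ attached to a Coxeter element of the Weyl group.
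\end{abstract}

\maketitle

\section{Introduction}

A count of parameters suggests that the Zariski-dense representations in a semisimple group $\G$ of a group with $k$ generators and $m$ relators form, up to conjugacy, a variety of dimension $(k-m-1)\dim\G$. For random presentations, Becker, Breuillard and Varj\'u have announced a proof of this under the Generalized Riemann Hypothesis (see~\cite{bbv}, the survey~\cite{bg}, and~\cite{bb} for the expansion theorem on which it rests). Earlier, Kozma and Lubotzky~\cite{kl} had shown that random groups with many relators have essentially no linear representations of a given degree.
\par
The critical case is that of deficiency one, $m=k-1$. The character variety is then a finite set of algebraic points, the analogue of the set of roots of a random polynomial. But whereas the degree of a polynomial is given in advance, here the number of points is unknown. B\'ezout's theorem bounds it by a multiple of $n^{(k-1)\dim\G}$, where $n$ is the length of the relators. This bound ignores the solutions lost at infinity, and the intersection at infinity is very far from being proper. The lower bounds announced in~\cite{bbv} come from the Galois action and from mixing in finite groups of Lie type, and to our knowledge they are at most linear in $n$. The purpose of this paper is to determine the true order of magnitude.
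\par
Let $F$ be the free group on $a_1,\ldots,a_k$, with $k\geq 2$, and let $1\leq m\leq k-1$. We choose independent words $w_1,\ldots,w_m$ of length $n$ in the letters $a_j^{\pm1}$ according to one of the two usual models. In the \emph{unreduced model}, each is uniform among all $(2k)^n$ words, so that it is given by a simple random walk on $F$. In the \emph{reduced model}, each is uniform among the cyclically reduced words. All our results hold in both models. We write $w=(w_1,\ldots,w_m)$ and
$$
\Gamma_w=\langle a_1,\ldots,a_k\mid w_1,\ldots,w_m\rangle .
$$
A homomorphism $\rho\colon\Gamma_w\to\G(\Cc)$ is \emph{locally rigid} if its conjugacy class is open in $\Hom(\Gamma_w,\G(\Cc))$. Let $N_{\G}(w)$ be the number of conjugacy classes of locally rigid homomorphisms with Zariski-dense image. This is the number of isolated points of the variety of Zariski-dense characters, and hence its cardinality whenever it is finite.

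\begin{theorem}\label{th-main}
Let $\G$ be a connected semisimple algebraic group over $\Cc$, let $k\geq 2$ and $m=k-1$. There exist constants $c>0$ and $C>0$ such that the following hold for all $n\geq 1$.
\begin{enumerate}
\item For every $w$, we have $N_{\G}(w)\leq Cn^{(k-1)\dim\G}$.
\item We have
$$
\proba\bigl(N_{\G}(w)\geq c\,n^{(k-1)\dim\G}\bigr)\geq 1-C\exp(-cn^{1/5}).
$$
\item Give $\G$ its split $\Qq$-structure, and fix a prime $p$ and an embedding $\Qq_p\subset\Cc$. Then \emph{(ii)} remains true if we count only the classes of homomorphisms $\rho\colon\Gamma_w\to\G(\Qq_p)$ with unbounded Zariski-dense image and with $H^1(\Gamma_w,\Ad\rho)=0$.
\end{enumerate}
The constants depend on $\G$ and $k$, and in \emph{(iii)} also on $p$.
\end{theorem}

No unproved hypothesis is used, nor any result of~\cite{bbv}. For fewer relators the representation variety has larger dimension, and the corresponding problem is to find its degree. When $\G$ is almost simple and simply connected, we show in Corollary~\ref{cor-degree} that its Zariski-dense components of the expected dimension have total degree of order $n^{m\dim\G}$.

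\begin{example}
(1) A random group $\langle a_1,a_2\mid w\rangle$ has $\asymp n^3$ isolated Zariski-dense characters in $\SL(2,\Cc)$. It has $\asymp n^8$ in $\SL(3,\Cc)$, and $\asymp n^{248}$ in $\mathbf{E}_8(\Cc)$. No such lower bound holds for all words, since a primitive word gives a cyclic group.
\par
(2) Take $\G=\SL(2)$ and $k=2$. Suppose that the Zariski-dense characters form a single finite Galois orbit, which is the generic behaviour announced under GRH in~\cite{bbv}. Then $\Gamma_w$ has a well-defined trace field. The theorem shows that, with high probability, this number field has degree $\asymp n^3$, and that a positive proportion of its embeddings in $\overline{\Qq}_p$ have image in $\Qq_p$, for any fixed $p$.
\end{example}

The exponent has a simple explanation for $\SL(2)$ and $k=2$. A representation in $\SL(2,\Qq_p)$ turns the relator into a path in the Bruhat--Tits tree, and this path normally escapes at linear speed. Requiring it to turn back at a given letter is one condition on the representation. There are three parameters, so we can impose three such ``folds'', and the path can then close up into a tripod. The three letters can be chosen in about $n^3$ ways. In general we fold each relator at $\dim\G$ places, along simple roots prescribed by a power of a Coxeter element.

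\begin{remark}
Several of our tools have close antecedents. Parameters at which a random product first grows and then cancels were studied in one-parameter families by Gorodetski and Kleptsyn~\cite{gk}. The hypersurfaces on which a random word has a given trace were studied by Deroin and Dujardin~\cite{dd}. Lemma~\ref{lm-chain} is an ultrametric form of the avalanche principle of Goldstein and Schlag~\cite{gs}, and locating a tangency by successive approximation at growing scales is familiar from work of Young~\cite{young}. The elements $z_i(\psi)$ of Section~\ref{sec-model} are the braid matrices of~\cite{mellit,cggs}, and their product over the simple roots is Steinberg's cross-section~\cite{steinberg}.
\end{remark}

The next three sections are preparatory. In Section~\ref{sec-model} we solve the equation which describes a folded relator. In Section~\ref{sec-base} we use the rigidity of $S$-arithmetic groups to find a representation of $F$ near which enough folds can be imposed independently. Section~\ref{sec-products} contains the estimates for products of $p$-adic matrices. In Section~\ref{sec-folding} we attach a representation of $\Gamma_w$ to every good choice of positions for the folds, and show that it essentially determines these positions. In Section~\ref{sec-final} we count the good choices and deduce the theorem. Section~\ref{sec-comments} lists some questions that remain open.

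\medskip
\textbf{Notation.} We write $|b|$ for the length of a word $b$, and $\rho(b)$ for the image under $\rho$ of the element of $F$ that it represents. The notations $f\ll g$ and $f=O(g)$ are synonymous, and $f\asymp g$ means $f\ll g\ll f$. We fix a prime $p$ and put $K=\Qq_p$. Vector spaces over $K$ with a given basis, their duals and their exterior squares carry the sup norm, and linear maps carry the operator norm. Linear forms are written as row vectors. Balls are closed, and $\Lip(f)$ is the Lipschitz constant of $f$. The degree of an affine variety is the sum of the degrees of its irreducible components.

\section{An equation attached to a Coxeter element}\label{sec-model}

From here until \S\ref{ssec-proof}, $\G$ is an almost simple, simply connected Chevalley group scheme over $\Zz$, of rank $r$ and dimension $d$.

\subsection{Fundamental representations}

Let $\T$ be the standard maximal torus, and $\U$, $\U^-$ the standard opposite maximal unipotent subgroups, with root subgroups $x_\beta$. Let $\alpha_i$, $\omega_i$ and $s_i$, for $1\leq i\leq r$, be the simple roots, the fundamental weights and the simple reflections. Characters of $\T$ are also viewed as linear forms on $\mathfrak{a}=X_*(\T)\otimes\Rr$. Let $\dot s_i$ be the image of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ in the copy of $\SL(2)$ attached to $\alpha_i$, and put $z_i(\psi)=x_{\alpha_i}(\psi)\dot s_i$. For $\tau\in\T$, we have
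\begin{equation}\label{eq-commute}
\tau z_i(\psi)=z_i(\alpha_i(\tau)\psi)\,s_i(\tau).
\end{equation}

Let $V_i$ be the irreducible representation of highest weight $\omega_i$, with a basis of weight vectors spanning a $\G(\Zz_p)$-stable lattice. We write $\|g\|_i$ for the norm of $g\in\G(K)$ acting on $V_i$, and Lipschitz constants of maps to $\G(K)$ are measured in these representations. Let $e_i$ be the highest basis vector, $f_i$ the corresponding coordinate form, and
$$
\Delta_i(g)=f_i\,g\,e_i .
$$
The big cell $\U^-\T\U$ is the open set where all $\Delta_i$ are invertible, and $\Delta_i(v\tau gu)=\omega_i(\tau)\Delta_i(g)$ for $v\in\U^-$, $\tau\in\T$, $u\in\U$. Moreover $\Delta_i(z_i(\psi))=\psi$, while $z_j(\psi)$ fixes $e_i$ and $f_i$ if $j\neq i$.

\subsection{The model equation}

Divide the simple roots into two sets of pairwise orthogonal roots, and number them so that one of these sets comes first. Let $h$ be the Coxeter number. There are $hr/2$ positive roots, so that $d=(h+1)r$. For $j\in\Zz/d\Zz$, let $i(j)\in\{1,\ldots,r\}$ be congruent to $j$ modulo $r$. We use two classical facts~\cite[Ch.~V, \S6 and its Exercise 2]{bourbaki}. First, a Coxeter element has order $h$ and fixes no non-zero vector of $\mathfrak{a}$. Second, the first $hr/2$ terms of the sequence $s_{i(1)},s_{i(2)},\ldots$ form a reduced expression of the longest element $w_0$ of the Weyl group, and so do the next $hr/2$ terms.

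\begin{proposition}\label{pr-model}
Let $R$ be a commutative $\Qq$-algebra and $\tau=(\tau_j)\in\T(R)^d$. The equation
\begin{equation}\label{eq-model}
\tau_1z_{i(1)}(\psi_1)\,\tau_2z_{i(2)}(\psi_2)\cdots\tau_dz_{i(d)}(\psi_d)=1
\end{equation}
has a unique solution in $R^d$, which we denote $\psi_j=\Theta_j(\tau)$. Each $\Theta_j$ is either zero, or a rational multiple of a character $\chi_j$ of $\T^d$ such that
\begin{equation}\label{eq-negative}
\chi_j(\lambda,\ldots,\lambda)=-r\,\omega_{i(j)}(\lambda)\qquad\text{for all }\lambda\in\mathfrak{a}.
\end{equation}
\end{proposition}

\begin{proof}
We use~(\ref{eq-commute}) to move all the $\tau_j$ to the right. After multiplying the unknowns by units, the equation becomes $\prod_j z_{i(j)}(\psi_j)=\tau'$ for some $\tau'\in\T(R)$. Along a reduced expression of $w_0$, the product of the $z_i(\psi)$ runs bijectively over $\U(R)\dot w_0$, where $\dot w_0$ is the product of the $\dot s_i$. Hence the product of the first $hr$ factors is $uv\zeta$, where $\zeta=\dot w_0^2\in\T$ and $(u,v)$ runs bijectively over $\U(R)\times\U^-(R)$. The product $y$ of the last $r$ factors satisfies $\Delta_i(y)=\psi_{hr+i}$. The equation $uv\zeta y=\tau'$ has a solution $(u,v)$ if and only if $y\in\U^-\zeta^{-1}\tau'\U$, and this solution is then unique. The condition on $y$ means that $\psi_{hr+i}=\omega_i(\zeta^{-1}\tau')$ for all $i$. This proves existence and uniqueness, and shows that $\Theta_j$ is a regular function on $\T^d$.
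\par
Put $c_j=\Theta_j(1)\in\Qq$, and define an endomorphism $\beta$ of $\T^d$ by
$$
\beta(\eta)_j=s_{i(j-1)}(\eta_{j-1})\,\eta_j^{-1}\qquad(j\in\Zz/d\Zz).
$$
By~(\ref{eq-commute}), we have
$$
\beta(\eta)_j\,z_{i(j)}\bigl(\alpha_{i(j)}(\eta_j)c_j\bigr)=s_{i(j-1)}(\eta_{j-1})\,z_{i(j)}(c_j)\,s_{i(j)}(\eta_j)^{-1}.
$$
The product over $j$ telescopes to $1$, and therefore $\Theta_j(\beta(\eta))=c_j\alpha_{i(j)}(\eta_j)$.
\par
If $H\in\mathfrak{a}^d$ is killed by $\beta$, then $H_1$ is fixed by $(s_r\cdots s_1)^{h+1}=s_r\cdots s_1$, so $H=0$. Thus $\beta$ is an isogeny. It follows that $\Theta_j=0$ if $c_j=0$, and that otherwise $\Theta_j=c_j\chi_j$ for a character with $\chi_j(\beta(H))=\alpha_{i(j)}(H_j)$.
\par
Finally, let $H$ be the solution of $\beta(H)=(\lambda,\ldots,\lambda)$, that is, of
$$
H_{j+1}-H_j=-\alpha_{i(j)}(H_j)\,\alpha_{i(j)}^{\vee}-\lambda .
$$
By uniqueness, $H_{j+r}=H_j$. Summing over a period gives $\sum_{j=1}^r\alpha_j(H_j)\alpha_j^\vee=-r\lambda$, which is~(\ref{eq-negative}).
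\end{proof}

\begin{example}
For $\SL(2)$, let $\tau_j$ have diagonal entries $(c_j,c_j^{-1})$, where $j\in\Zz/3\Zz$. Then $\Theta_j=-c_{j+2}/(c_jc_{j+1})$. The three values are small exactly when the numbers $\log|c_j|$ satisfy the strict triangle inequalities, as the sides of a tripod do.
\end{example}

\subsection{Reduction to the model}

Let $G_1$ be the kernel of reduction modulo $p$ on $\G(\Zz_p)$. We identify it, and each coset $G_1\dot s_i$, with $(p\Zz_p)^d$ by means of the coordinates on the big cell centered at $1$.

\begin{lemma}\label{lm-normal}
For $j\in\Zz/d\Zz$, let $J_j\in G_1\dot s_{i(j)}$, and let $\tau_j\in\T(K)$ be such that all $q_{ij}=\alpha_i(\tau_j)^{-1}$ lie in $p\Zz_p$. There exist $\theta_j\in\T(\Zz_p)\cap G_1$, $\psi_j\in p\Zz_p$ and $g\in G_1$ such that
$$
g^{-1}(\tau_1J_1\cdots\tau_dJ_d)\,g=\tau_1\theta_1z_{i(1)}(\psi_1)\cdots\tau_d\theta_dz_{i(d)}(\psi_d).
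$$
Their coordinates are given by fixed power series with coefficients in $\Zz_p$ in the $q_{ij}$ and the coordinates of the $J_j$. The power series
$$
E_j=\omega_{i(j)}(\theta_j)\psi_j-\Delta_{i(j)}(J_j)
$$
belongs to the ideal generated by the variables $q$.
\end{lemma}

\begin{proof}
Let $\U^{(i)}\subset\U$ be the product of the root subgroups other than that of $\alpha_i$; it is normalized by $\dot s_i$. We introduce further unknowns $v_j\in\U^-$ and $u_{j+1}\in\U^{(i(j))}$, and put $u_j^q=\tau_j^{-1}u_j\tau_j$ and $v_j^q=\tau_jv_j\tau_j^{-1}$. Both operations multiply each root coordinate by a non-constant monomial in the $q_{ij}$. Consider the system
\begin{equation}\label{eq-system}
u_j^q\,J_j\,u_{j+1}^{-1}\,v_{j+1}^q=v_j\,\theta_j\,z_{i(j)}(\psi_j)\qquad(j\in\Zz/d\Zz),
\end{equation}
in which we treat the $q_{ij}$ as variables. For $q=0$ it reads $J_j=v_j\theta_jz_{i(j)}(\psi_j)u_{j+1}$. The map
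$$
(v,\theta,\psi,u)\mapsto v\theta z_i(\psi)u=v\theta\, x_{\alpha_i}(\psi)(\dot s_iu\dot s_i^{-1})\,\dot s_i
$$
is an isomorphism over $\Zz$ from $\U^-\times\T\times\Aa^1\times\U^{(i)}$ to $\U^-\T\U\dot s_i$. So the Jacobian of~(\ref{eq-system}) with respect to the unknowns is invertible over $\Zz$ at the trivial solution, where $q=0$ and $J_j=\dot s_{i(j)}$. By the formal implicit function theorem, the system is solved by power series with integral coefficients and no constant terms. These converge when the variables lie in $p\Zz_p$. Applying $\Delta_{i(j)}$ to the equation for $q=0$ shows that $E_j$ vanishes there.
\par
Put $g_j=u_j^{-1}v_j^q$. Then $\tau_jv_j^{-1}u_j^q=g_j^{-1}\tau_j$, so~(\ref{eq-system}) gives $\tau_j\theta_jz_{i(j)}(\psi_j)=g_j^{-1}\tau_jJ_jg_{j+1}$. We take $g=g_1$.
\end{proof}

\section{An arithmetic representation and its folds}\label{sec-base}

All our representations will be $p$-adically close to a single representation of $F$, which does not depend on the relators. The following lemma is in the spirit of~\cite{sv}.

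\begin{lemma}\label{lm-base}
There is a homomorphism $\rho_0\colon F\to\G(K)$ whose image $\Lambda$ is a subgroup of finite index in $\G(\Zz[1/p])$.
\end{lemma}

\begin{proof}
Choose $\tau\in\T(\Zz[1/p])$ such that the $\alpha_i(\tau)$ are distinct negative powers of $p$. Put $u=x_{\alpha_1}(1)\cdots x_{\alpha_r}(1)$, and send $a_1$ to $\tau$, $a_2$ to $u\dot w_0$, and any other generator to $1$.
\par
The image $\Lambda$ contains $u\tau'u^{-1}$, where $\tau'=\dot w_0\tau\dot w_0^{-1}$. The commutator of $\tau$ with this element lies in $\U$, and its coordinates in $\U/[\U,\U]$ are $(\alpha_i(\tau)-1)(1-\alpha_i(\tau'))\neq0$. By Vandermonde's determinant, its conjugates by $1,\tau,\ldots,\tau^{r-1}$ span $\U/[\U,\U]$ over $\Qq$. They therefore generate a Zariski-dense subgroup of $\U(\Qq)$, which is commensurable with $\U(\Zz)$. Hence there is an integer $e\geq 1$ such that $\Lambda$ contains $x_\beta(e\Zz)$ for all $\beta>0$. Conjugating by powers of $\tau$, we see that $\Lambda$ contains the congruence subgroup $\U(e\Zz[1/p])$. This subgroup is normalized by $u$, and its conjugate by $u\dot w_0$ is also in $\Lambda$. So $u^{-1}\Lambda u$ contains both $\U(e\Zz[1/p])$ and $\U^-(e\Zz[1/p])$. These two groups generate a subgroup of finite index in $\G(\Zz[1/p])$, by a theorem of Tits~\cite{tits} for $r\geq2$ and of Vaserstein~\cite{vaserstein} for $r=1$ (see also~\cite{venky}).
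\end{proof}

We fix $\rho_0$ from now on. Its kernel is non-trivial, since $\Lambda$ has a non-abelian solvable subgroup. Let $\mathfrak{g}$ be the Lie algebra of $\G$ over $K$. The group $\Lambda$ is Zariski-dense, and it is $S$-arithmetic for $S=\{\infty,p\}$, with $S$-rank $2r\geq2$. By Margulis~\cite[Ch.~VIII, Th.~B]{margulis}, the first cohomology of such a group vanishes in every finite-dimensional representation of characteristic zero. In particular,
\begin{equation}\label{eq-rigid}
H^1(\Lambda,\mathfrak{g})=0 .
\end{equation}

A \emph{fold of type $i$} consists of elements $y^-,y,y^+$ of $F$, an element $g\in\G(\Zz)$, and an element $\tau\in\T(K)$ with $|\alpha_j(\tau)|>1$ for all $j$, such that
$$
\rho_0(y^-)=g\tau g^{-1},\qquad\rho_0(y)=1,\qquad\rho_0(y^+)=(g\dot s_i)\tau(g\dot s_i)^{-1}.
$$
Since $\Lambda$ has finite index, there is a fold of type $i$ with any prescribed $g\in\G(\Zz)$ and $y\in\ker\rho_0$: it suffices to take for $\tau$ a suitable power of $\rho_0(a_1)$.
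\par
The element $\tau$ is regular, so the map $(\kappa,\sigma)\mapsto\kappa\sigma\kappa^{-1}$ from $\G\times\T$ to $\G$ is a submersion at $(g,\tau)$ and at $(g\dot s_i,\tau)$. For $\rho$ near $\rho_0$ in $\Hom(F,\G(K))=\G(K)^k$, we can therefore write
$$
\rho(y^\pm)=\kappa^\pm\sigma^\pm(\kappa^\pm)^{-1},
$$
where $\kappa^\pm\in\G(\Zz_p)$ and $\sigma^\pm\in\tau\T(\Zz_p)$ are analytic functions of $\rho$, chosen independently of $y$, with $\kappa^-(\rho_0)=g$ and $\kappa^+(\rho_0)=g\dot s_i$. We put
$$
J=(\kappa^-)^{-1}\rho(y)\,\kappa^+,\qquad\varphi=\Delta_i(J).
$$
Thus $J(\rho_0)=\dot s_i$ and $\varphi(\rho_0)=0$, and for every $N\geq1$ we have
\begin{equation}\label{eq-pattern}
\rho\bigl((y^-)^Ny\,(y^+)^N\bigr)=\kappa^-(\sigma^-)^N\,J\,(\sigma^+)^N(\kappa^+)^{-1}.
\end{equation}

\begin{lemma}\label{lm-span}
For each $i$, the differentials at $\rho_0$ of the functions $\varphi$ attached to folds of type $i$ span a space of dimension at least $(k-1)d$.
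\end{lemma}

\begin{proof}
The tangent space at $\rho_0$ is the space of cocycles $Z^1(F,\mathfrak{g})$, which has dimension $kd$. Let $c$ be a cocycle killed by all these differentials. We compare a fold with the one obtained from it on replacing $y$ by $1$. This gives
$$
f_i\,\bigl(\Ad(g^{-1})c(y)\bigr)\,\dot s_ie_i=0\qquad\text{for all }g\in\G(\Zz),\ y\in\ker\rho_0 .
$$
The linear form $X\mapsto f_iX\dot s_ie_i$ is non-zero on the root space of $\alpha_i$, and $\G(\Zz)$ acts irreducibly on $\mathfrak{g}$. Hence $c$ vanishes on $\ker\rho_0$. It thus comes from a cocycle of $\Lambda$, and is a coboundary by~(\ref{eq-rigid}). The coboundaries form a space of dimension $d$.
\end{proof}

Put $D=md$, so that $D\leq(k-1)d$. We use indices $\nu=(l,j)$ with $1\leq l\leq m$ and $j\in\Zz/d\Zz$, and we write $i(\nu)=i(j)$ and $\nu\pm1=(l,j\pm1)$. By Lemma~\ref{lm-span}, we can choose successively a fold of type $i(\nu)$ for each $\nu$, in such a way that the $D$ functions $\varphi_\nu$ have independent differentials at $\rho_0$.
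\par
Taking products of exponentials along a basis of $\mathfrak{g}$ made of nilpotent elements gives a morphism $\Aa^{kd}\to\G^k$ which sends $0$ to $\rho_0$ and is \'etale there. Its restriction to a suitable linear subspace is a morphism
$$
\Pi\colon\Aa^D\to\G^k,
$$
defined over $K$, such that $(\varphi_\nu\circ\Pi)_\nu$ is a system of analytic coordinates near $0$. We write $\rho_t$ for the representation with coordinates $t\in K^D$, and regard $\kappa_\nu^\pm$, $\sigma_\nu^\pm$ and $J_\nu$ as functions of $t$. By construction,
\begin{equation}\label{eq-coord}
\Delta_{i(\nu)}(J_\nu(t))=t_\nu .
\end{equation}

For small $t$, the group $\rho_t(F)$ is unbounded, because it contains a conjugate of $\sigma_\nu^+$. It also acts absolutely irreducibly on $\mathfrak{g}$, since this is an open condition. The Lie algebra of its Zariski closure is a non-zero invariant subspace, so $\rho_t(F)$ is Zariski-dense.

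\section{Products of $p$-adic matrices}\label{sec-products}

Let $\mu\colon\G(K)\to\mathfrak{a}$ be the Cartan projection. All the weights of $V_i$ other than $\omega_i$ are dominated by the weight $\omega_i-\alpha_i$, so that
\begin{equation}\label{eq-cartan}
\|g\|_i=e^{\omega_i(\mu(g))},\qquad\|{\wedge^2}g\|_i=e^{-\alpha_i(\mu(g))}\|g\|_i^2 .
\end{equation}

\subsection{Large deviations}

A \emph{random block} of length $\ell$ is a word chosen uniformly among all words of length $\ell$ in the unreduced model, and among all reduced words of length $\ell$ in the reduced model. Its letters form a Markov chain, whether they are read from the left or from the right.

\begin{proposition}\label{pr-ld}
There is $\lambda\in\mathfrak{a}$, with $\alpha_i(\lambda)>0$ for all $i$, which has the following property. For every $\eps>0$, there are $c>0$ and a neighbourhood $\mathcal{U}$ of $\rho_0$ such that, for $\rho\in\mathcal{U}$, unit vectors $x\in V_i$ and $f\in V_i^*$, and a random block $b$ of length $\ell$, the three numbers
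$$
\log\|\rho(b)\|_i,\qquad\log\|\rho(b)x\|,\qquad\log\|f\rho(b)\|
$$
lie within $\eps\ell$ of $\ell\omega_i(\lambda)$ with probability $1-O(e^{-c\ell})$. The implied constant is independent of $\rho$, $x$, $f$ and $\ell$.
\end{proposition}

\begin{proof}
We use the following result~\cite[Th.~4.28, Cor.~10.15]{bq}. Let $g_1,g_2,\ldots$ be independent, identically distributed invertible matrices over a local field, with a finite first moment, whose support generates a strongly irreducible and proximal semigroup. Then $\ell^{-1}\log\|g_\ell\cdots g_1x\|$ converges in $L^1$ to the first Lyapunov exponent, uniformly over unit vectors $x$, and this exponent is strictly larger than the second one. The group $\Lambda$ is strongly irreducible and proximal on each $V_i$ and on its dual, since it is Zariski-dense and contains $\rho_0(a_1)$.
\par
We claim that $\ell^{-1}\log\|f\rho_0(b)\|$ converges in $L^1$ to a constant, uniformly in $f$, even after conditioning on the first letter of $b$. In the unreduced model, this follows at once from the quoted result.
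\par
In the reduced model, cut an infinite random reduced word before each occurrence of $a_1$. After an initial segment, the pieces are independent and identically distributed, and their lengths have exponential tails. Their products are all the reduced words which begin with $a_1$ and do not end with $a_1^{-1}$. These words map onto $\Lambda$. Indeed, for any $M$, the non-trivial normal subgroup $\ker\rho_0$ contains reduced words $y_1=a_1^M\cdots a_1^{-M}$ and $y_2=a_2^M\cdots a_2^{-M}$, and if $|u|<M$ then $y_1uy_2$ reduces to a word of the required form. So the quoted result applies to the pieces. If $\bar\ell$ is their mean length, the word formed by the initial segment and the next $\lfloor\ell/\bar\ell\rfloor$ pieces has length $\ell+o(\ell)$ in probability. One letter changes $\log\|f\rho_0(b)\|$ by $O(1)$, and the claim follows.
\par
Reading words from the right, we obtain the same statement for $\log\|\rho_0(b)x\|$. The norm of a matrix is the largest norm of a row, and also of a column. Hence the two limits agree, and they define $\omega_i(\lambda)$. By~(\ref{eq-cartan}), $\alpha_i(\lambda)$ is a positive multiple of the difference between the first two Lyapunov exponents on $V_i$, so it is positive.
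\par
Now choose $\ell_0$ so that, for blocks of length $\ell_0$, all the conditional expectations above lie within $\eps\ell_0/2$ of $\ell_0\omega_i(\lambda)$. Let $\mathcal{U}$ be the set of $\rho$ such that $\rho(u)\rho_0(u)^{-1}$ and $\rho_0(u)^{-1}\rho(u)$ lie in $\G(\Zz_p)$ whenever $|u|\leq\ell_0$. For such $\rho$ and $u$, the norms of $f\rho(u)$ and $\rho(u)x$ are the same as for $\rho_0$. Cutting $b$ into stretches of $\ell_0$ letters, we express $\log\|f\rho(b)\|$, up to a bounded error, as a sum of bounded increments whose conditional means lie within $\eps\ell_0/2$ of $\ell_0\omega_i(\lambda)$. Azuma's inequality gives the estimate for $f\rho(b)$. The argument for $\rho(b)x$ is the same, and the estimate for the norm follows by taking basis vectors.
\end{proof}

Note that $\omega_i(\lambda)>0$ for all $i$. We fix $\gamma>0$ with $\alpha_i(\lambda)\geq3\gamma$ for all $i$, and we always assume that $\eps\leq\gamma/100$. A word $b$ is \emph{regular} at $\rho$ if
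$$
\bigl|\log\|\rho(b)\|_i-|b|\,\omega_i(\lambda)\bigr|\leq\eps|b|\qquad\text{for all }i.
$$
The absolute values of the entries in a row or column of a Cartan matrix add up to at most $5$. So by~(\ref{eq-cartan}), a regular word satisfies $\|{\wedge^2}\rho(b)\|_i\leq e^{-2\gamma|b|}\|\rho(b)\|_i^2$.

\subsection{Chains}

Let $V$ be a $K$-vector space with a basis. For non-zero vectors $x$, $y$ and a non-zero linear map $g$ defined on $V$, put
$$
\dist(x,y)=\frac{\|x\wedge y\|}{\|x\|\|y\|},\qquad\delta(g,x)=\frac{\|gx\|}{\|g\|\|x\|}\leq1 .
$$
The first of these is an ultrametric distance on the projective space. If $\dist(x,y)<\delta(g,x)$, then $\delta(g,y)=\delta(g,x)$, as one sees by scaling $x$ and $y$ to unit vectors with $\|x-y\|=\dist(x,y)$. For $g\in\GL(V)$, we also have
\begin{equation}\label{eq-contract}
\dist(gx,gy)\leq\frac{\|{\wedge^2}g\|}{\|g\|^2}\,\frac{\dist(x,y)}{\delta(g,x)\,\delta(g,y)} .
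\end{equation}

A \emph{chain} $(f;g_1,\ldots,g_s;x)$ consists of a non-zero linear form $f$, elements $g_j\in\GL(V)$ and a non-zero vector $x$, together with lengths $\ell_1,\ldots,\ell_s\geq1$ whose consecutive ratios lie in $[1/2,2]$. We require that $\|{\wedge^2}g_j\|\leq e^{-2\gamma\ell_j}\|g_j\|^2$ for $1\leq j\leq s$, and that
\begin{equation}\label{eq-linked}
\|g_jg_{j+1}\|\geq e^{-2\eps\max(\ell_j,\ell_{j+1})}\|g_j\|\|g_{j+1}\|\qquad(0\leq j\leq s),
\end{equation}
where $g_0=f$, $g_{s+1}=x$ and $\ell_0=\ell_{s+1}=0$. The transpose of a chain, read backwards, is a chain. We write $x_j=g_{j+1}\cdots g_sx$ and $M_j=\ell_1+\cdots+\ell_j$.

\begin{lemma}\label{lm-chain}
Let $(f;g_1,\ldots,g_s;x)$ be a chain, and let primes refer to a second chain.
\begin{enumerate}
\item We have $\delta(g_j,x_j)\geq e^{-4\eps\ell_j}$ for $1\leq j\leq s$, and $\delta(f,x_0)\geq e^{-2\eps\ell_1}$.
\item If the two chains begin with the same $g_1,\ldots,g_u$, with the same lengths, then $\dist(x_0,x_0')\leq e^{-\gamma M_u}$.
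\item If the two chains have the same lengths, and $\eta_j=\|g_j'g_j^{-1}-1\|<1$ for $1\leq j\leq s$, then
$$
\dist(x_0,x_0')\leq\max_{1\leq j\leq s+1}e^{-\gamma M_{j-1}}\eta_j,\qquad\text{where }\eta_{s+1}=\dist(x,x').
$$
\item For every unit vector $y$, the vector $g_1\cdots g_sy$ lies within $e^{-\gamma M_s}\prod_{j=1}^s\|g_j\|$ of the line $Kx_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta_j$ be the exponential factor in~(\ref{eq-linked}). To prove (i), we show by descending induction that $\delta(g_j,x_j)\geq\delta_j$. For $j=s$ this is~(\ref{eq-linked}). For $j<s$, let $y$ be a vector on which $g_jg_{j+1}$ attains its norm. The product of $\delta(g_{j+1},y)$ and $\delta(g_j,g_{j+1}y)$ is at least $\delta_j$, hence so is each factor. Both $\delta_j$ and $\delta_{j+1}$ are at least $e^{-4\eps\ell_{j+1}}$, so~(\ref{eq-contract}) gives
$$
\dist(g_{j+1}y,x_j)\leq e^{-2\gamma\ell_{j+1}}\delta_j^{-1}\delta_{j+1}^{-1}<\delta_j .
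$$
Therefore $\delta(g_j,x_j)=\delta(g_j,g_{j+1}y)\geq\delta_j$.
\par
By~(\ref{eq-contract}), $g_j$ contracts distances by a factor $e^{-\gamma\ell_j}$ on the set where $\delta(g_j,\cdot)\geq e^{-4\eps\ell_j}$. Together with (i), this gives (ii). In (iii), $g_j'g_j^{-1}$ preserves norms and moves each point of the projective space by at most $\eta_j$. Hence $\delta(g_j',\cdot)=\delta(g_j,\cdot)$ and
$$
\dist(x_{j-1},x_{j-1}')\leq\max\bigl(e^{-\gamma\ell_j}\dist(x_j,x_j'),\eta_j\bigr),
$$
and (iii) follows by induction. For (iv), take $\|x\|=1$ and put $P=\prod\|g_j\|$. The distance in question is $\|g_1\cdots g_sy\wedge x_0\|/\|x_0\|$. The numerator is at most $e^{-2\gamma M_s}P^2$, and the denominator is at least $e^{-4\eps M_s}P$ by (i).
\end{proof}

\section{Folding the relators}\label{sec-folding}

This section is deterministic: $w$ is any $m$-tuple of words of length $n$, which we read cyclically. We choose the following data, in this order.
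\begin{itemize}
\item A number $\eps>0$, smaller than $\gamma/100$ and $1/(10d)$. It must also be small in terms of $\G$ and $\lambda$, as specified in the proof of Proposition~\ref{pr-solution}.
\item A ball $B\subset K^D$ centered at $0$, on which the functions of Section~\ref{sec-base} are given by convergent power series, $J_\nu\in G_1\dot s_{i(\nu)}$, and $\rho_t$ is Zariski-dense and lies in the neighbourhood $\mathcal{U}$ of Proposition~\ref{pr-ld}.
\item A constant $C\geq1$ such that $J_\nu$, $\kappa_\nu^\pm$ and $(\kappa_\nu^\pm)^{-1}$ are $e^C$-Lipschitz on $B$, and such that for all words $b$, all $t,t'\in B$ and all $i$,
\begin{equation}\label{eq-lip}
\|\rho_{t'}(b)\rho_t(b)^{-1}-1\|_i\leq e^{C|b|}|t-t'|,\qquad\|\rho_t(b)^{-1}\rho_{t'}(b)-1\|_i\leq e^{C|b|}|t-t'| .
\end{equation}
\item A large integer $L\geq10C/\gamma$, such that $e^{-10CL}$ is smaller than the radius of $B$. One more condition on $L$ appears in Section~\ref{sec-final}.
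\item An integer $N$, large in terms of everything above.
\end{itemize}
Finally, $n$ is large in terms of all these. We put
$$
S=\lfloor n^{1/5}\rfloor,\qquad\ell_s=L+s,\qquad M_s=\ell_1+\cdots+\ell_s,\qquad\varrho_s=e^{-10C(L+1)-\gamma M_s},
$$
with $M_0=0$. Since $\gamma L\geq10C$, we have
\begin{equation}\label{eq-radius}
\varrho_{s-1}\leq e^{-10C\ell_s}\qquad(s\geq1).
\end{equation}

\subsection{Placements}

The \emph{pattern} $P_\nu$ is the reduced word which represents $(y_\nu^-)^Ny_\nu(y_\nu^+)^N$. A \emph{placement} is a family of integers $(n_\nu)$ with
$$
jn/d\leq n_{(l,j)}\leq jn/d+\eps n\qquad(1\leq l\leq m,\ 1\leq j\leq d).
$$
There are $\asymp n^D$ placements. The \emph{site} $\nu=(l,j)$ of a placement is the interval of $|P_\nu|$ positions of $w_l$ which begins at $n_\nu$ modulo $n$. The \emph{gap} $\nu$ is the subword of $w_l$ between the sites $\nu-1$ and $\nu$. Its length is $n/d+O(\eps n)$.
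\par
We cut the gaps into blocks. Moving to the right from the site $\nu$, we mark off consecutive blocks $b^+_{\nu,1},\ldots,b^+_{\nu,S}$ of lengths $\ell_1,\ldots,\ell_S$. Moving to the left, we mark off $b^-_{\nu,1},\ldots,b^-_{\nu,S}$ in the same way. What remains of each gap is cut, by a rule which does not depend on $w$, into \emph{middle blocks} of lengths between $\ell_S$ and $2\ell_S$. For $t\in B$ and $1\leq i\leq r$, the gap $\nu$ then gives a sequence
\begin{equation}\label{eq-gap}
\bigl(f_i(\kappa_{\nu-1}^+)^{-1};\ \rho_t(b^+_{\nu-1,1}),\ \rho_t(b^+_{\nu-1,2}),\ \ldots,\ \rho_t(b^-_{\nu,1});\ \kappa_\nu^-e_i\bigr)
\end{equation}
in the representation $V_i$. Two neighbouring terms are \emph{linked} at $t$ if they satisfy~(\ref{eq-linked}) for every $i$, the lengths being those of the blocks. We consider the following conditions on $t$.
\begin{itemize}
\item[$(\mathrm{C}_s)$] For $1\leq s\leq S$: each block $b^\pm_{\nu,s}$ is regular at $\rho_t$, and is linked to its neighbour on the side of the site $\nu$. (For $s=1$, this neighbour is an end term of~(\ref{eq-gap}).)
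\item[$(\mathrm{C}_{S+1})$] Each middle block is regular at $\rho_t$, and is linked to both its neighbours.
\end{itemize}
If they all hold, then~(\ref{eq-gap}) is a chain.
\par
If $(\mathrm{C}_s)$ holds at $t$, then it holds on the ball of radius $\varrho_{s-1}$ around $t$. Indeed, it involves the norms of words of length at most $4\ell_s$. By~(\ref{eq-lip}) and~(\ref{eq-radius}), on this ball the matrices of these words are only multiplied by isometries, on whichever side we wish. For $s=1$ the end terms also move, but by less than $e^{-2\eps\ell_1}$, which does not affect~(\ref{eq-linked}).
\par
Suppose that $(\mathrm{C}_1),\ldots,(\mathrm{C}_s)$ hold on a ball $B'\subset B$ of radius $\varrho_{s-1}$, where $1\leq s\leq S+1$. For each $i$ and $\nu$, we define a vector $X^+_{\nu,s}(t)\in V_i$ as follows. If $s\leq S$, let $x$ be the first basis vector on which $\rho_t(b^+_{\nu,s})$ attains its norm; it does not depend on $t\in B'$. Then
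$$
\bigl(f_i(\kappa_\nu^+)^{-1};\ \rho_t(b^+_{\nu,1}),\ldots,\rho_t(b^+_{\nu,s});\ x\bigr)
$$
is a chain, and $X^+_{\nu,s}$ is its vector $x_0$. If $s=S+1$, we take the vector $x_0$ of the chain~(\ref{eq-gap}) of the gap $\nu+1$. In both cases, let $\xi^+_{\nu,s}$ be the multiple of
$$
(\sigma_\nu^+)^N(\kappa_\nu^+)^{-1}X^+_{\nu,s}
$$
on which $f_i$ takes the value $1$; it exists by Lemma~\ref{lm-chain}(i). Symmetrically, the blocks to the left of the site define a linear form $X^-_{\nu,s}$, and $\xi^-_{\nu,s}$ is the multiple of $X^-_{\nu,s}\kappa_\nu^-(\sigma_\nu^-)^N$ which takes the value $1$ on $e_i$. We also put $\xi^+_{\nu,0}=e_i$ and $\xi^-_{\nu,0}=f_i$. Taking $i=i(\nu)$ for each $\nu$, we obtain a map
$$
\Phi_s\colon B'\to K^D,\qquad\Phi_s(t)=\bigl(\xi^-_{\nu,s}(t)\,J_\nu(t)\,\xi^+_{\nu,s}(t)\bigr)_\nu .
$$
By~(\ref{eq-coord}), $\Phi_0$ is the identity.

\begin{lemma}\label{lm-xi}
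There are numbers $\eps_N$, independent of $n$, $s$, $w$ and the placement, and tending to $0$ as $N\to\infty$, such that on $B'$ we have
$$
\|\xi^\pm_{\nu,s}-\xi^\pm_{\nu,0}\|\leq\eps_N,\qquad\Lip(\xi^\pm_{\nu,s})\leq\eps_N,\qquad\|\xi^\pm_{\nu,s}-\xi^\pm_{\nu,s-1}\|\leq\eps_Ne^{-\gamma M_{s-1}}
$$
for all $i$ and $\nu$. In particular, for $N$ large enough,
\begin{equation}\label{eq-phi}
\Lip(\Phi_s-\mathrm{id})\leq\tfrac12,\qquad|\Phi_s-\Phi_{s-1}|\leq\varrho_{s-1}\qquad\text{on }B'.
\end{equation}
\end{lemma}

\begin{proof}
We treat the sign $+$; the other follows by transposition. Let $Y_s$ be the multiple of $(\kappa^+_\nu)^{-1}X^+_{\nu,s}$ with $f_iY_s=1$. By Lemma~\ref{lm-chain}(i), $\|Y_s\|\leq e^{2\eps\ell_1}$. Any two vectors with these two properties satisfy $\|Y-Y'\|\leq\|Y\wedge Y'\|\leq e^{4\eps\ell_1}\dist(Y,Y')$.
\par
We apply Lemma~\ref{lm-chain}(iii) to the chains at two points of $B'$, using~(\ref{eq-lip}). For $j\leq S$, the $j$-th block contributes at most $e^{-\gamma(j-1)L+C(L+j)}$ to the Lipschitz constant of $X^+_{\nu,s}$ in projective space. When $s=S+1$, each later term contributes at most $e^{-\gamma SL+2C(L+S)}$. All these numbers are at most $e^{2C\ell_1}$. For $s\geq2$, Lemma~\ref{lm-chain}(ii) gives $\dist(X^+_{\nu,s},X^+_{\nu,s-1})\leq e^{-\gamma M_{s-1}}$. So, with $Y_0=e_i$, the three quantities
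$$
\|Y_s\|,\qquad\Lip(Y_s),\qquad e^{\gamma M_{s-1}}\|Y_s-Y_{s-1}\|
$$
are bounded independently of $N$, $n$, $s$, $w$ and the placement.
\par
The vector $\xi^+_{\nu,s}$ is obtained from $Y_s$ by multiplying each coordinate of weight $\chi\neq\omega_i$ by the $N$-th power of $\chi(\sigma_\nu^+)/\omega_i(\sigma_\nu^+)$. This ratio has absolute value at most $p^{-1}$, so by the ultrametric inequality its $N$-th power has absolute value and Lipschitz constant $O(p^{-N})$. This proves the three estimates. They imply~(\ref{eq-phi}), since $\|J_\nu\|\leq1$ and $\Lip(J_\nu)\leq e^C$.
\end{proof}

We now attach to the placement a sequence of parameters $t_s$, and write $B_s$ for the ball of radius $\varrho_s$ around $t_s$. We begin with $t_0=0$. Let $1\leq s\leq S+1$, and suppose that $\Phi_{s-1}(t_{s-1})=0$ and that $(\mathrm{C}_1),\ldots,(\mathrm{C}_{s-1})$ hold on $B_{s-1}$. If $(\mathrm{C}_s)$ does not hold at $t_{s-1}$, we say that the placement \emph{fails at step $s$}, and we stop. Otherwise $(\mathrm{C}_s)$ holds on $B_{s-1}$, and by~(\ref{eq-phi}) the map $t\mapsto t-\Phi_s(t)$ is a contraction of $B_{s-1}$ into itself. We let $t_s$ be its fixed point. Then $B_s\subset B_{s-1}$, and since $\Phi_s$ is an isometry,
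\begin{equation}\label{eq-small}
|\Phi_s(t)|\leq\varrho_s\leq e^{-\gamma M_s}\qquad\text{for }t\in B_s .
\end{equation}

The point of this procedure is that $t_{s-1}$ depends only on the blocks $b^\pm_{\nu,u}$ with $u<s$. Each new block is therefore tested at a parameter which was chosen without looking at it.
\par
A placement is \emph{locally good} if each site $\nu$ carries the pattern $P_\nu$ and there is no failure at steps $1,\ldots,S$. It is \emph{good} if, in addition, it does not fail at step $S+1$.

\subsection{The representation attached to a good placement}

\begin{proposition}\label{pr-solution}
For every good placement, there is $t\in B_S$ such that $\rho_t(w_l)=1$ for all $l$, and such that the map $t\mapsto(\rho_t(w_l))_l\in\G(K)^m$ has invertible differential at this point.
\end{proposition}

\begin{proof}
All functions below are analytic functions on $B_S$, where the sequences~(\ref{eq-gap}) are chains. Let $W_\nu$ be the word in the gap $\nu$, and put
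$$
A_\nu=(\sigma^+_{\nu-1})^N(\kappa^+_{\nu-1})^{-1}\rho_t(W_\nu)\,\kappa_\nu^-(\sigma_\nu^-)^N .
$$
By~(\ref{eq-pattern}), $\rho_t(w_l)$ is conjugate to $A_{(l,1)}J_{(l,1)}\cdots A_{(l,d)}J_{(l,d)}$.
\par
The number $\Delta_i(A_\nu)$ is $\omega_i(\sigma^+_{\nu-1}\sigma_\nu^-)^N$ times the product of the terms of~(\ref{eq-gap}). By regularity and Lemma~\ref{lm-chain}(i),
$$
\log|\Delta_i(A_\nu)|=\frac nd\,\omega_i(\lambda)+O(\eps n).
$$
Changing one factor at a time, and using~(\ref{eq-lip}) for blocks of length at most $2\ell_S=o(n)$, we also get
$$
\log\Lip(\Delta_i(A_\nu))\leq\frac nd\,\omega_i(\lambda)+O(\eps n).
$$
For $n$ large, the implied constants here depend only on $\G$ and $\lambda$. In particular $A_\nu$ lies in the big cell. We write $A_\nu=v_\nu\tau_\nu u_\nu$, so that $\omega_i(\tau_\nu)=\Delta_i(A_\nu)$. Every character $\chi$ of $\T^d$ is a Laurent monomial in the fundamental weights. Hence the absolute value and the Lipschitz constant of $\chi(\tau_{(l,1)},\ldots,\tau_{(l,d)})$ are both at most
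$$
\exp\Bigl(\frac nd\,\chi(\lambda,\ldots,\lambda)+O_\chi(\eps n)\Bigr).
$$
We apply this to the functions $\alpha_i(\tau_\nu)^{-1}$ and to the characters $\chi_j$ of Proposition~\ref{pr-model}. For each of these finitely many characters, $\chi(\lambda,\ldots,\lambda)$ is negative, by Proposition~\ref{pr-ld} and~(\ref{eq-negative}). Our condition on $\eps$ is that all the resulting bounds be at most $e^{-c_0n}$, for some $c_0>0$.
\par
Next, by definition we have $v_\nu e_i=\xi^+_{\nu-1,S+1}$ and $f_iu_\nu=\xi^-_{\nu,S+1}$ for every $i$. The map $v\mapsto(ve_i)_i$ is a closed embedding of $\U^-$, since it is an orbit map of a unipotent group with trivial stabilizer. The same is true of $u\mapsto(f_iu)_i$. So Lemma~\ref{lm-xi} shows that, for $N$ large, $v_\nu$ and $u_\nu$ lie in $G_1$ and have Lipschitz constants $O(1)$. Put $\tilde J_\nu=u_\nu J_\nu v_{\nu+1}$. Then $\tilde J_\nu\in G_1\dot s_{i(\nu)}$ and $\Lip(\tilde J_\nu)=O(1)$. The element $\rho_t(w_l)$ is conjugate to $\prod_j\tau_{(l,j)}\tilde J_{(l,j)}$, and
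$$
\bigl(\Delta_{i(\nu)}(\tilde J_\nu)\bigr)_\nu=\Phi_{S+1}.
$$

Lemma~\ref{lm-normal}, applied for each $l$, gives functions $\theta_\nu$, $\psi_\nu$ and $E_\nu$. A power series with coefficients in $\Zz_p$ is bounded by $1$ and is $1$-Lipschitz when its variables lie in $p\Zz_p$. Hence $\Lip(\theta_\nu)=O(1)$, and both $|E_\nu|$ and $\Lip(E_\nu)$ are $O(e^{-c_0n})$.
\par
For $\nu=(l,j)$, let $\Theta_\nu$ be the value of $\Theta_j$ at $(\tau_{(l,1)}\theta_{(l,1)},\ldots,\tau_{(l,d)}\theta_{(l,d)})$. It satisfies the same bounds as $E_\nu$. By Proposition~\ref{pr-model}, the equations $\rho_t(w_l)=1$ are equivalent to the equations $\psi_\nu=\Theta_\nu$. Now
$$
\bigl(\omega_{i(\nu)}(\theta_\nu)(\psi_\nu-\Theta_\nu)\bigr)_\nu=\Phi_{S+1}+\Psi,\qquad\text{where }\Psi_\nu=E_\nu-\omega_{i(\nu)}(\theta_\nu)\Theta_\nu .
$$
Both $|\Psi|$ and $\Lip(\Psi)$ are $O(e^{-c_0n})$, whereas $\varrho_S\geq\exp(-O(n^{2/5}))$. So for $n$ large, the map $t\mapsto t-\Phi_{S+1}(t)-\Psi(t)$ is a contraction of $B_S$ into itself. Its fixed point is the required solution.
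\par
Finally, suppose that a tangent vector at this point is killed by the differential of $t\mapsto(\rho_t(w_l))_l$. The uniqueness in Proposition~\ref{pr-model}, applied to the ring of dual numbers over $K$, shows that it is killed by the differentials of all $\psi_\nu-\Theta_\nu$. It is therefore killed by the differential of $\Phi_{S+1}+\Psi$. This map is an isometry, so the vector is zero. Since $D=\dim\G^m$, the differential is invertible.
\end{proof}

The next result says that the positions of the folds can be read off from the representation, up to a bounded error.

\begin{proposition}\label{pr-distinct}
A given $t\in B$ belongs to the ball $B_S$ of at most $O(1)$ good placements, where the implied constant is independent of $t$, $w$ and $n$.
\end{proposition}

\begin{proof}
Let $(n_\nu)$ and $(n'_\nu)$ be two such placements. Fix $\nu$, put $i=i(\nu)$ and $H=|n_\nu-n'_\nu|$. It suffices to bound $H$, which we may assume to be large. Let $s\leq S$ be the largest index with $M_s+|P_\nu|\leq H/2$, so that $M_s\gg\min(H,S^2)$. Let $W$ be the subword formed by the site $\nu$ of the second placement and its first $s$ blocks on each side. We estimate $\|\rho_t(W)\|_i$ in two ways.
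\par
For the second placement, apply Lemma~\ref{lm-chain}(iv) to the chains on both sides of the site. Let $Q$ be the product of the norms of the $2s$ blocks, and scale $X^\pm_{\nu,s}$ to have norm $1$. We obtain
$$
\|\rho_t(W)\|_i\ll Q\max\bigl(|X^-_{\nu,s}\,\rho_t(P_\nu)\,X^+_{\nu,s}|,\ e^{-\gamma M_s}\bigr).
$$
By~(\ref{eq-pattern}), the first term in the maximum is $O(|\Phi_s(t)|)$. Using~(\ref{eq-small}) and regularity, we find
$$
\log\|\rho_t(W)\|_i\leq2M_s(\omega_i(\lambda)+\eps)-\gamma M_s+O(1).
$$

For the first placement, $W$ lies inside one gap, within distance $2H$ of a site. The blocks of this placement which meet $W$ thus have length $\ll\min(H^{1/2},S)\ll M_s^{1/2}$. We discard the incomplete blocks at the two ends of $W$, which changes the logarithm of the norm by $O(M_s^{1/2})$. Lemma~\ref{lm-chain}(i) and regularity, applied to the remaining blocks, give
$$
\log\|\rho_t(W)\|_i\geq2M_s(\omega_i(\lambda)-5\eps)-O(M_s^{1/2}).
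$$
Therefore $(\gamma-12\eps)M_s\ll M_s^{1/2}$, and $M_s$ is bounded. Since $S$ is large, $H$ is bounded.
\end{proof}

\section{Representations of random groups}\label{sec-final}

We now let $w$ be random again. The following theorem is the general form of our result.

\begin{theorem}\label{th-general}
Let $\G$ be almost simple and simply connected, let $1\leq m\leq k-1$ and $D=m\dim\G$, and let $\Pi\colon\Aa^D\to\G^k$ be the morphism of Section~\ref{sec-base}. There is $c>0$ such that, with probability $1-O(\exp(-cn^{1/5}))$, there are at least $cn^D$ points $z\in\Qq_p^D$ with the following properties:
\begin{enumerate}
\item the representation $\Pi(z)$ factors through $\Gamma_w$, and has unbounded Zariski-dense image;
\item the composite of $\Pi$ with the word map $w\colon\G^k\to\G^m$ is \'etale at $z$.
\end{enumerate}
The constants depend only on $\G$, $k$ and $p$.
\end{theorem}

In the unreduced model, disjoint subwords of a relator are independent random blocks. In the reduced model, we use the following substitute.

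\begin{lemma}\label{lm-indep}
Consider $u\geq1$ disjoint cyclic intervals in a uniformly chosen cyclically reduced word of length $n$. The joint law of the corresponding subwords is at most $2^u$ times the law of $u$ independent random blocks. If the intervals are followed by at least one free position each, it is also at least $2^{-u-1}$ times that law.
\end{lemma}

\begin{proof}
Put $q=2k-1\geq3$. The number of cyclically reduced words is the trace of the $n$-th power of the transition matrix, namely $q^n+k+(k-1)(-1)^n$, and it lies between $q^n$ and $2q^n$. Prescribe reduced words of total length $e$ on the intervals. We fill the other positions one after another around the cycle. This shows that there are at most $q^{n-e}$ completions, and at least $(1-1/q)^uq^{n-e}$ under the additional assumption. Independent random blocks take the prescribed values with probability $(q/(q+1))^uq^{-e}$.
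\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-general}]
By Propositions~\ref{pr-solution} and~\ref{pr-distinct}, it suffices to show that there are $\gg n^D$ good placements with the stated probability.
\par
We first consider a single block. Fix $t\in B$, and let $b$ be a random block whose left neighbour is given, and acts on $V_i$ as a matrix or a linear form $g$. Let $f$ be a unit multiple of a row of $g$ of largest norm. Then $\|g\rho_t(b)\|\geq\|g\|\|f\rho_t(b)\|$. So by Proposition~\ref{pr-ld}, $b$ is regular and linked to its neighbour with probability $1-O(e^{-c|b|})$. For a given right neighbour, the same holds with a column in place of a row. These constants do not depend on $L$ or $N$.
\par
Fix a placement, and let $\pi>0$ be the probability that $D$ independent random blocks of lengths $|P_\nu|$ are equal to the patterns. It does not depend on $n$. By Lemma~\ref{lm-indep}, all sites carry their patterns with probability at least $2^{-D-m}\pi$.
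\par
Let $s\leq S$. Each site, together with its first $s-1$ blocks on both sides, forms an interval. The letters in these $D$ intervals determine whether step $s$ is reached. If it is, they also determine $t_{s-1}$ and the neighbours to which the blocks $b^\pm_{\nu,s}$ must be linked. We apply Lemma~\ref{lm-indep} to these intervals and one of the $2D$ new blocks. It follows that the probability that all patterns are present and that the placement fails at step $s$ is $O(\pi e^{-c(L+s)})$, with constants independent of $L$ and $N$. Our last condition on $L$ is that the sum of these bounds over $s\geq1$ be at most $2^{-D-m-1}\pi$. The number $Y$ of locally good placements then satisfies
$$
\expect(Y)\gg n^D .
$$

In the same way, the probability that a given placement fails at step $S+1$ is $O(ne^{-cS})$; here we use the $D$ intervals together with at most two middle blocks. So with probability $1-O(n^{D+1}e^{-cS})$, every locally good placement is good.
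\par
It remains to show that $Y$ is rarely small. It is defined for all $m$-tuples of words, and changing one letter changes it by $O(M_Sn^{D-1})$, since only the placements with a site within distance $M_S$ of that letter are affected. In the unreduced model, Azuma's inequality gives
\begin{equation}\label{eq-azuma}
\proba\bigl(Y<\tfrac12\expect(Y)\bigr)\leq\exp(-c'n/M_S^2)\leq\exp(-c''n^{1/5}).
\end{equation}
The same inequality holds for $m$ independent uniform reduced words. Indeed, two non-backtracking sequences can be coupled so that, as long as they differ, they merge at the next step with probability at least $2/3$. Two sequences with different initial letters then differ in at most $3/2$ places on average. So the martingale obtained by revealing the letters in order still has increments $O(M_Sn^{D-1})$.
\par
Finally, the reduced model is obtained from uniform reduced words by conditioning on an event of probability at least $2^{-m}$. Hence $\expect(Y)\gg n^D$ for uniform reduced words as well. Applying~(\ref{eq-azuma}) to them and conditioning, we get $Y\gg n^D$ in the reduced model, outside an event of probability at most $2^m\exp(-c''n^{1/5})$.
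\end{proof}

We fix an embedding $\Qq_p\subset\Cc$ and a closed embedding of $\G$ in an affine space. Let $Z_w$ be the union of those irreducible components of $\Hom(\Gamma_w,\G(\Cc))\subset\G(\Cc)^k$ which have codimension $m\dim\G$ and contain a Zariski-dense representation.

\begin{corollary}\label{cor-degree}
Under the assumptions of Theorem~\ref{th-general}, we have $\deg Z_w\asymp n^{m\dim\G}$ with probability $1-O(\exp(-cn^{1/5}))$. The upper bound holds for every $w$ and every connected semisimple group.
\end{corollary}

\begin{proof}
We use B\'ezout's inequality $\deg(X\cap X')\leq\deg X\cdot\deg X'$ (see~\cite[Ex.~8.3.6 and 12.3.1]{fulton}). The representation variety is cut out in $\G^k$ by polynomials of degree $O(n)$. Take $D$ general linear combinations of them. Outside the representation variety, their common zero set has codimension $D$ or is empty. So every component of $Z_w$ is a component of this zero set, and $\deg Z_w\ll n^D$.
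\par
At each point $\Pi(z)$ given by Theorem~\ref{th-general}, the word map is a submersion, so that $\Pi(z)\in Z_w$. Moreover, $z$ is isolated in $\Pi^{-1}(\Hom(\Gamma_w,\G(\Cc)))$. For any subvariety $Z$ of $\G^k$, intersecting $\Aa^D\times Z$ with the graph of $\Pi$ shows that $\Pi^{-1}(Z)$ has $O(\deg Z)$ isolated points. Hence $\deg Z_w\gg n^D$.
\end{proof}

\subsection{Proof of Theorem~\ref{th-main}}\label{ssec-proof}

Let $m=k-1$. A Zariski-dense representation has finite centralizer, so its conjugacy class has dimension $\dim\G$. If it is locally rigid, the closure of this class is a component of $Z_w$, and distinct classes give distinct components. Part (i) thus follows from Corollary~\ref{cor-degree}. Since (iii) implies (ii), it remains to prove (iii).
\par
Assume first that $\G$ is almost simple and simply connected, and let $\rho=\Pi(z)$ be given by Theorem~\ref{th-general}. The word map is a submersion at $\rho$. So the representation variety is smooth at $\rho$, and its tangent space $Z^1(\Gamma_w,\Ad\rho)$ has dimension $(k-m)\dim\G=\dim\G$. This is also the dimension of the conjugacy class and of the space of coboundaries. Hence $\rho$ is locally rigid and $H^1(\Gamma_w,\Ad\rho)=0$. The closures of the conjugacy classes in $\G^k$ have bounded degree. By the last argument in the proof of Corollary~\ref{cor-degree}, each class therefore accounts for $O(1)$ of the points $z$. This proves (iii) in this case.
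\par
In general, write the simply connected cover of $\G$ as a product of almost simple groups $\G_j$. With the required probability, we have for every $j$ a set of $\gg n^{(k-1)\dim\G_j}$ classes as in (iii). We choose one from each set. The resulting representation in the product is unbounded and has vanishing $H^1$, and it is locally rigid. By Goursat's lemma, it is Zariski-dense unless two of its components correspond under an isomorphism of adjoint groups. Given one component, this excludes only $O(1)$ classes for another, so a proportion $1-O(1/n)$ of the choices are Zariski-dense. Composition with the isogeny to $\G$ preserves all these properties, and its fibres on conjugacy classes have bounded size. This completes the proof. \qed

\section{Comments and questions}\label{sec-comments}

Our method constructs isolated representations, and it does not exclude Zariski-dense components of excessive dimension. The statement that $N_{\G}(w)$ counts all Zariski-dense characters therefore requires, in addition, the finiteness theorem announced in~\cite{bbv}.
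\par
We have determined only an order of magnitude. Does $N_{\G}(w)/n^{(k-1)\dim\G}$ converge in probability? If it does, one would like to express the limit in terms of Lyapunov exponents, perhaps through the bifurcation currents of~\cite{dd}. One may also ask for the limiting proportion of the characters which are defined over $\Qq_p$, and for its dependence on $p$.
\par
Finally, the exponent $1/5$ comes from our choice of block lengths, and we have not tried to improve it. It is natural to ask whether the exceptional set in Theorem~\ref{th-main} is exponentially small.

\end{document}
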